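\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcg}{\operatorname{MCG}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\Lox}{\operatorname{Lox}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}

\title{Hierarchically Hyperbolic Extensions Force Geometric Finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
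\noindent Let $G$ be a subgroup of the mapping class group of a closed surface $S$ whose $\pi_1(S)$-extension is a hierarchically hyperbolic group. We prove that $G$ quasi-isometrically embeds in the curve complex once finitely many curve stabilizers are coned off. If $G$ has no partial pseudo-Anosov elements, then $G$ is parabolically geometrically finite, which is a converse to a conjecture of Dowdall, Durham, Leininger, and Sisto. If $G$ does not contain $\Z\times F_2$, then $G$ is undistorted. In particular, a hierarchically hyperbolic surface bundle over a surface has finite or quasi-isometrically embedded monodromy, and the Atiyah--Kodaira groups are not hierarchically hyperbolic.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed orientable surface of genus at least 2 and fix $z\in S$. The kernel of the forgetful map $\mcg(S;z)\to\mcg(S)$ is $\pi_1(S)$. The full preimage $E_G$ of a subgroup $G<\mcg(S)$ is therefore an extension
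\[1\to\pi_1(S)\to E_G\to G\to 1.\]
These are the fundamental groups of oriented $S$-bundles with injective monodromy.

By work of Farb and Mosher \cite{FM} and Hamenst\"adt \cite{Ham}, $E_G$ is Gromov hyperbolic if and only if $G$ is \emph{convex cocompact}; see also \cite{MS}. Convex cocompactness means that $G$ is finitely generated and its orbit map into the curve complex $\C(S)$ is a quasi-isometric embedding \cite{KL08,Ham}. Mosher asked for a similar equivalence between a notion of geometric finiteness for $G$ and a weaker form of hyperbolicity for $E_G$ \cite{Mos}. Dowdall, Durham, Leininger, and Sisto proposed that the weaker form should be hierarchical hyperbolicity \cite{DDLS}.

One direction of this proposal is supported by a growing list of examples. The group $E_G$ is a hierarchically hyperbolic group (HHG) when $G$ is a lattice Veech group \cite{DDLS}, a multicurve stabilizer \cite{Rus}, a finitely generated Veech group \cite{Bon}, or a parabolically geometrically finite group with cyclic peripherals \cite{DDLRS}. This paper addresses the other direction. We assume that $E_G$ has \emph{some} HHG structure, with no relation to the topology of $S$, and deduce geometric finiteness of $G$. Write $G_c$ for the stabilizer in $G$ of a curve $c$.

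\begin{defn}\label{defn:wgf}
A finitely generated group $G<\mcg(S)$ is \emph{weakly geometrically finite} if there are curves $c_1,\dots,c_k$ on $S$, with $k\geq 0$, so that:
\begin{enumerate}
\item each $G_{c_i}$ is finitely generated;
\item every infinite reducible subgroup of $G$ has a finite index subgroup that is conjugate in $G$ into some $G_{c_i}$;
\item if $\widehat G$ is the Cayley graph of $G$ with the cosets of the $G_{c_i}$ coned off, then the orbit map $\widehat G\to\C(S)$ is a quasi-isometric embedding.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:A}
If $G<\mcg(S)$ and $E_G$ is an HHG, then $G$ is weakly geometrically finite.
\end{thm}

A group $G$ is \emph{parabolically geometrically finite} (PGF) if it is hyperbolic relative to finitely many subgroups that are virtually abelian groups of multitwists, and the corresponding coned-off Cayley graph equivariantly quasi-isometrically embeds in $\C(S)$. It was conjectured in \cite{DDLS} that PGF groups have hierarchically hyperbolic extensions. We prove the converse, subject only to the obvious obstruction. A \emph{partial pseudo-Anosov} is a reducible element of infinite order with no non-trivial power that is a multitwist.

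\begin{thm}\label{thm:B}
Suppose $E_G$ is an HHG. Then $G$ is PGF if and only if $G$ contains no partial pseudo-Anosov.
\end{thm}

Together with the main theorem of \cite{DDLRS}, this extends the equivalence of Farb, Mosher, and Hamenst\"adt to a class of groups with cusps.

\begin{cor}\label{cor:iff}
Let $G<\mcg(S)$.
\begin{enumerate}
\item Suppose $G$ is torsion free and contains no partial pseudo-Anosov and no $\Z^2$. Then $E_G$ is an HHG if and only if $G$ is PGF.
\item Suppose every infinite order element of $G$ is pseudo-Anosov. Then $E_G$ is an HHG if and only if it is Gromov hyperbolic.
\end{enumerate}
\end{cor}

The second item applies to the atoroidal surface bundles of Kent and Leininger \cite{KL24}. Our third theorem also controls the geometry inside the cusps, and it allows partial pseudo-Anosovs.

\begin{thm}\label{thm:C}
Suppose $E_G$ is an HHG. If $G$ does not contain $\Z\times F_2$, then $G$ is undistorted in $\mcg(S)$.
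\end{thm}

The hypothesis on $G$ holds for all hyperbolic groups and all groups hyperbolic relative to abelian subgroups. For bundles over a hyperbolic base we need not assume that the monodromy is injective.

\begin{cor}\label{cor:bundles}
Let $M$ be an oriented $S$-bundle over an aspherical base whose fundamental group $Q$ is torsion free and hyperbolic. If $\pi_1(M)$ is an HHG, then the monodromy $Q\to\mcg(S)$ has finite image or is a quasi-isometric embedding. In particular, the fundamental groups of the Atiyah--Kodaira manifolds are not HHGs.
\end{cor}

The Atiyah--Kodaira groups are CAT(0) \cite{Sta}, so Corollary \ref{cor:bundles} fails if ``HHG'' is replaced by ``CAT(0) group''.

\subsection{Geometric finiteness in $\mcg(S)$}
Dowdall, Durham, Leininger, Russell, and Sisto ask which property of $G$ is equivalent to $E_G$ being an HHG \cite[Section 1.1]{DDLRS}. As a first case they single out groups hyperbolic relative to multitwist subgroups, and ask what conditions on the HHG structure would make such a group PGF. Theorem \ref{thm:B} settles that case: no condition on the structure is needed, and the only obstruction is a partial pseudo-Anosov in $G$. Definition \ref{defn:wgf} is close to the reducible geometric finiteness of \cite{ABDHMW}, but does not require relative hyperbolicity. It therefore includes $\mcg(S)$ and multicurve stabilizers. For PGF groups, undistortion is a theorem of Udall \cite{Uda}.

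We do not answer the question for all $G$. Theorem \ref{thm:A} holds for every subgroup, but its conclusion is not sufficient for $E_G$ to be an HHG (Example \ref{ex:not_sufficient}). We also do not know whether Theorem \ref{thm:C} holds for groups containing $\Z\times F_2$.

\subsection{Outline of the paper}
Section \ref{sec:background} collects background and Section \ref{sec:sketch} sketches the proofs. In Section \ref{sec:surface} we show that an acylindrical action of $\pi_1(S)$ on a hyperbolic graph produces a coarsely Lipschitz map from $\C(S)$ to the quotient. Section \ref{sec:products} contains results on product regions and centralizers in an arbitrary HHG. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:wgf}, Theorem \ref{thm:C} in Section \ref{sec:undistorted}, and the corollaries in Section \ref{sec:applications}.

\section{Background and notation}\label{sec:background}

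\subsection{Coarse geometry and hyperbolic spaces}
Finitely generated groups carry left-invariant word metrics. A quantity is \emph{bounded} or \emph{uniform} if its bound is independent of the points and domains that vary in the statement. We write $x\approx y$ for points at bounded distance, and $A\lesssim B$ if $A\leq CB+C$ for a uniform $C$. To \emph{cone off} a subgroup is to join any two elements in the same left coset by an edge. We write $C_E(\cdot)$ and $N_E(\cdot)$ for centralizers and normalizers in a group $E$.

If $\Sigma$ is a finite subset of a finitely generated group $E$ and $x^{-1}sx=y^{-1}sy$ for all $s\in\Sigma$, then $yx^{-1}$ centralizes $\Sigma$. This gives the following pigeonhole principle.
\begin{itemize}
\item[(P)] If the elements of $\Sigma$ move all points of $\Omega\subseteq E$ a bounded distance, then $\Omega$ lies in finitely many cosets $C_E(\Sigma)x$.
\end{itemize}

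An action on a hyperbolic space has \emph{general type} if it has a loxodromic element and no finite orbit in the boundary. In such an action, a normal subgroup has bounded orbits or is again of general type. We use the following facts about $\delta$-hyperbolic spaces, where $(x|y)_p$ is the Gromov product.
\begin{itemize}
\item[(G1)] There is $\epsilon=\epsilon(\delta)>0$ so that $e^{-\epsilon(x_0|x_n)_p}\leq 6\sum_{i=1}^n e^{-\epsilon(x_{i-1}|x_i)_p}$ for all points $p,x_0,\dots,x_n$ with $n\geq 1$ \cite[Chapter 7]{GH}.
\item[(G2)] If $g,h$ are isometries and $d(o,go)$, $d(o,ho)$ are large compared to $\delta$ and $(go|ho)_o$, then $\langle g,h\rangle$ contains a loxodromic \cite[Chapter 9]{CDP}.
\item[(G3)] A loxodromic element of an acylindrical action of a finitely generated group is a Morse element of that group \cite{DGO,Sis}. A group quasi-isometric to a product of two unbounded connected graphs has no Morse element.
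\item[(G4)] Two general type actions of a finitely generated group on countable hyperbolic graphs have a common loxodromic, since a random element is loxodromic in each \cite{MT}.
\end{itemize}

\subsection{Surfaces and mapping class groups}
Let $S^z$ be $S$ with $z$ marked and let $K=\pi_1(S,z)$. We write $E=E_G$ and let $q\colon E\to G$ be the quotient map. Conjugation of $K$ by $E$ is the usual action of mapping classes on $\pi_1(S,z)$. Since $S$ is closed, every curve on $S^z$ remains essential in $S$. Mapping class groups act acylindrically on curve complexes \cite{Bow08}, and $K$ contains independent pseudo-Anosov elements of $\mcg(S;z)$ \cite{Kra}.

Let $Y\subseteq S$ be a connected non-annular subsurface with fundamental group $K_Y<K$. Then $q(N_E(K_Y))$ is the stabilizer $G_Y$ of $Y$, and $q(C_E(K_Y))$ is the kernel of $G_Y\to\mcg(Y)$. Here boundary components of $Y$ are treated as punctures. If $\gamma\in K$ represents a curve $c$, then $q(C_E(\gamma))$ has index at most 2 in $G_c$.

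We call a subgroup of $\mcg(S)$ or $\mcg(S;z)$ \emph{pure} if it acts trivially on $H_1(S;\Z/3)$. The following facts are in \cite{Iva}.
\begin{itemize}
\item[(M1)] An infinite subgroup without pseudo-Anosov elements is reducible.
\item[(M2)] A pure subgroup is torsion free, and it is finitely generated abelian or contains $F_2$. If it preserves a multicurve, it preserves each curve and each complementary component. On each component of the complement of its canonical reduction multicurve, it acts trivially or contains a pseudo-Anosov. The elements acting trivially on all these components are multitwists about that multicurve.
\end{itemize}

Fix a marking of $S$ and identify elements of $\mcg(S)$ with its translates. We use the subsurface projections $\pi_Y$, the distances $d_Y$, the bounded geodesic image theorem, and the distance formula of \cite{MM}. We also use the Behrstock inequality \cite{Beh} and the following facts.
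\begin{itemize}
\item[(M3)] The connected subsurfaces can be given finitely many colors so that distinct subsurfaces of the same color overlap \cite{BBF}.
\item[(M4)] Let $f$ be pure. Call $Y$ \emph{active} for $f$ if it is a pseudo-Anosov component of $f$ or the annulus about a curve of its canonical reduction multicurve. Then $\pi_Y(\langle f\rangle)$ has uniformly bounded diameter as $Y$ ranges over the subsurfaces that are not active.
\end{itemize}
For (M4), such a $Y$ crosses the reduction multicurve, lies in a component where $f$ is trivial, or lies properly in a pseudo-Anosov component. The first two cases are immediate and the third follows from the bounded geodesic image theorem.

\subsection{Hierarchically hyperbolic groups}
We refer to \cite{BHSII} for the definition. An HHG $E$ has a set of \emph{domains} with finitely many $E$-orbits. Two distinct domains are nested ($\propnest$), orthogonal ($\perp$), or transverse ($\trans$), and there is a unique maximal domain $T$. Chains of nested domains and sets of pairwise orthogonal domains have bounded size. If $W\nest V$ and $V\perp U$, then $W\perp U$.

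Each domain $V$ has a hyperbolic space $\HH(V)$ and a projection $\tau_V\colon E\to\HH(V)$. These are equivariant, uniformly coarsely Lipschitz, and coarsely onto. Put $d_V(x,y)=d(\tau_V(x),\tau_V(y))$. We call $V$ \emph{unbounded} if $\HH(V)$ is. The other $\HH(V)$ are uniformly bounded. Finite index subgroups of HHGs are HHGs. We need the following properties, of which (H1)--(H4) are in \cite{BHSII}.
\begin{itemize}
\item[(H1)] There is $\theta_0$ so that for each $\theta\geq\theta_0$, the distance $d(x,y)$ is comparable, up to additive and multiplicative constants, to the sum of those $d_V(x,y)$ that are at least $\theta$. In particular this sum is finite, and points whose projections are all close are close.
\item[(H2)] If $W\propnest V$ or $W\trans V$, there is a bounded set $\rho^W_V\subseteq\HH(V)$. If $\rho^W_V$ is far from a geodesic joining $\tau_V(x)$ and $\tau_V(y)$, then $d_W(x,y)$ is bounded.
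\item[(H3)] Any two points are joined by a \emph{hierarchy path}: a uniform quasi-geodesic whose projections are uniform unparametrized quasi-geodesics. Any three points have a \emph{median} $\mu(x,y,w)$ that projects near the center of their projections in each $\HH(V)$.
\item[(H4)] For each domain $V$ and $x,y\in E$, there is a point $x*_Vy\in E$ whose projection to $\HH(W)$ is near $\tau_W(x)$ if $W\nest V$, near $\tau_W(y)$ if $W\perp V$, and near $\rho^V_W$ otherwise. By (H1) it depends coarsely Lipschitzly on $x$ and $y$. We choose $\mu$ and $*$ equivariantly, and omit the subscript when $V$ is clear.
\item[(H5)] We may and do assume the structure has \emph{unbounded products}: if $U\neq T$ and some $V\nest U$ is unbounded, then some unbounded domain is orthogonal to $U$ \cite[Theorem 3.7]{ABD}.
\item[(H6)] Let $X$ be the Cayley graph of $E$ with an edge added between $x*_Uw$ and $y*_Uw$ for all $U\neq T$ and $x,y,w\in E$. Then $\tau_T\colon X\to\HH(T)$ is a quasi-isometry \cite{BHSasdim}, and $E$ acts acylindrically on $X$ \cite{BHSI}.
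\item[(H7)] For $a\in E$, let $\Lox(a)$ be the set of domains $V$ such that some power of $a$ fixes $V$ and is loxodromic on $\HH(V)$. This set is pairwise orthogonal, hence finite, and is permuted by $C_E(a)$. It is non-empty if $a$ has infinite order \cite[Theorem 3.1]{DHS}.
\item[(H8)] $E$ acts metrically properly and coboundedly on an injective metric space \cite{HHP}.
\end{itemize}

\section{A sketch of the proof}\label{sec:sketch}

The quotient $X/K$ of the graph in (H6) is a graph with vertex set $G$. The proof of Theorem \ref{thm:A} consists of two coarsely Lipschitz maps $\C(S)\to X/K\to\widehat G$. The first sends a curve to the image of its axis. In a hyperbolic 3-manifold of bounded geometry, this map is Lipschitz because two disjoint curves lie on a pleated surface of bounded diameter. We prove a version of this that needs only acylindricity. The second map exists because each product region of $E$ is covered, in one direction at a time, by cosets of subgroups that are quasi-isometric to products. Such subgroups must be reducible.

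For Theorem \ref{thm:C}, first suppose $E$ is hyperbolic. If $y\in E$ maps to $g\in G$, then for a suitable short $k\in K$ the geodesic from $1$ to $yky^{-1}$ passes near $y$. By thin triangles, $y$ is within about $\log|yky^{-1}|_K$ of $K$. This logarithm is at most linear in the length of $g$ in $\mcg(S)$, so $G$ is undistorted.

In an HHG, triangles fail to be thin because they contain rectangles. When $G$ does not contain $\Z\times F_2$, we show that one side of each rectangle has bounded image in $G$, once finitely many abelian subgroups are coned off. Triangles therefore become thin in this coned-off graph and the argument above applies. We then remove the cones using subsurface projections. This last step requires ruling out cancellation between the twisting in different abelian subgroups, for which we use the HHG structure again.

\section{Surface groups acting acylindrically}\label{sec:surface}

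In this section, $X$ is any $\delta$-hyperbolic graph with an acylindrical action of $K$. For $\gamma\in K$, let $\Min(\gamma)$ be the set of vertices $x$ minimizing $d(x,\gamma x)$. For a curve $c$ represented by $\gamma$, let $r(c)$ be the image of $\Min(\gamma)$ in $X/K$. This does not depend on the choice of $\gamma$.

The next theorem is modeled on Minsky's short curve projection for Kleinian surface groups \cite{Min}. Barnard \cite{Bar} and Bowditch \cite{Bow09} have given other coarse versions of the bounded diameter of pleated surfaces. Our proof follows a track through a triangulation and shows that its total drift is summable.

\begin{thm}\label{thm:lipschitz}
If $c$ and $c'$ are disjoint curves, then $r(c)\cup r(c')$ has uniformly bounded diameter. Hence $r\colon\C(S)\to X/K$ is coarsely Lipschitz.
\end{thm}

\begin{proof}
Take $\delta\geq1$ and let $O(\delta)$ denote a universal multiple of $\delta$. Triangulate $S$ with two vertices, one on each of $c$ and $c'$, so that $c$ and $c'$ are edges. The number $m$ of triangles depends only on $S$. Lift the triangulation to the plane $\widetilde S$.

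Choose $\gamma,\gamma'\in K$ representing $c,c'$, and any $x\in\Min(\gamma)$ and $x'\in\Min(\gamma')$. Send one vertex on the lift of $c$ preserved by $\gamma$ to $x$, do the same for $\gamma'$ and $x'$, and extend equivariantly. Map the edges equivariantly to geodesics. For each triangle choose, equivariantly, a \emph{center}: a vertex of $X$ that is $O(\delta)$-close to all three sides. The set $Z$ of centers and images of vertices consists of at most $m+2$ orbits.

We will find a uniform $D$ so that each vertex $p$ on the image of an edge is within $D$ of $Z$. The image of the 1-skeleton in $X/K$ is then a connected set covered by $m+2$ balls of radius $D$. This bounds the distance between the images of $x$ and $x'$, and proves the theorem.

By acylindricity, choose $\rho$, large compared to $\delta$, and $N$ so that at most $N$ elements of $K$ move two given points at distance $2\rho$ by $O(\delta)$. Let $D$ be much larger than $\rho$. Suppose $p$ lies on the image $[a_0,b_0]$ of an edge $e_0$ and $d(p,Z)>D$. Let $u,w$ be the points of $[a_0,b_0]$ at distance $\rho$ from $p$. Call an oriented edge with image $[a,b]$ \emph{aligned} if
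\[(a|a_0)_p\geq\rho\quad\text{and}\quad(b|b_0)_p\geq\rho.\]
The image of an aligned edge passes within $O(\delta)$ of $u$, $p$, and $w$.

\textbf{The track.} Let $\Delta_0$ be a triangle containing $e_0$. Suppose that we have distinct triangles $\Delta_0,\dots,\Delta_i$ and aligned edges $e_0,\dots,e_i$, where $e_j$ is a side of $\Delta_j$ with image $[a_j,b_j]$. Let $v$ be the image of the third vertex of $\Delta_i$, and let $s_i>D$ be the distance from $p$ to the center of $\Delta_i$. The center is close to a point of $[a_i,b_i]$ on one side of $p$. If it is on the side of $a_i$, then $(a_i|v)_p\geq s_i-O(\delta)$, and we let $e_{i+1}$ be the side with image $[a_{i+1},b_{i+1}]=[v,b_i]$. Otherwise $(b_i|v)_p\geq s_i-O(\delta)$, and we take $[a_{i+1},b_{i+1}]=[a_i,v]$. Let $\Delta_{i+1}$ be the other triangle containing $e_{i+1}$.

We claim that each integer occurs at most $12mN$ times among $s_0,\dots,s_i$. Record for each index $j$ the $K$-orbit of the pair $(\Delta_j,e_j)$, with $e_j$ oriented, and the side of $p$ on which the center lies. There are at most $12m$ possible records. Suppose $j$ and $l$ have the same record and $s_j=s_l$. The record and $s_j$ determine, up to $O(\delta)$, where $u$ and $w$ lie along $[a_j,b_j]$. So the element of $K$ taking $\Delta_j$ to $\Delta_l$ moves both $u$ and $w$ by $O(\delta)$. The claim follows from the choice of $N$.

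Now apply (G1) to the distinct consecutive terms of $a_0,\dots,a_{i+1}$. If there are at least two such terms, we obtain
\[e^{-\epsilon(a_0|a_{i+1})_p}\leq 72\,mN\sum_{s>D}e^{-\epsilon(s-O(\delta))}\leq e^{-\epsilon\rho}\]
for $D$ large. If there is only one, then $(a_0|a_{i+1})_p=d(p,a_0)\geq\rho$. The same holds for the $b_j$. Thus $e_{i+1}$ is aligned, and the construction continues until a triangle repeats.

\textbf{The track cannot close.} There are finitely many orbits of edges, so the $s_j$ are bounded above. By the claim, a triangle must repeat. The first repetition gives a simple closed curve in $\widetilde S$ that meets the 1-skeleton only in aligned edges, once in each. This curve encloses a vertex. That vertex lies on a lift of $c$ or $c'$, which is a properly embedded line and so crosses the curve in two different edges.

After translating, we may assume these edges have images $[\gamma^ix,\gamma^{i+1}x]$ and $[\gamma^jx,\gamma^{j+1}x]$ with $i\neq j$, the case of $c'$ being identical. Both pass within $O(\delta)$ of $p$, which is at distance more than $D$ from all the points $\gamma^lx$. In particular $d(x,\gamma x)$ is large. Since $x\in\Min(\gamma)$, we have $(\gamma^{-1}x|\gamma x)_x\leq O(\delta)$; otherwise a point of $[x,\gamma x]$ would be moved less than $x$. The concatenation of the segments $[\gamma^lx,\gamma^{l+1}x]$ is therefore a uniform quasi-geodesic. But it contains two points that are $O(\delta)$ apart in $X$ and at least $2D-O(\delta)$ apart along the path. This is impossible for large $D$.
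\end{proof}

\section{Product regions and centralizers}\label{sec:products}

In this section, $E$ is any HHG with unbounded products.

\subsection{Axial domains}
The stabilizer of a domain need not act coboundedly on its product region. We get around this by working with the following domains.

\begin{defn}
A domain $V$ is \emph{axial} if $\stab(V)$ contains an element that is loxodromic on $\HH(V)$. A pair $(V,x)$ is \emph{$R$-visible} if $d_V(x,x')\geq\theta_0$ for some $x'$ with $d(x,x')\leq R$.
\end{defn}

By (H1) and local finiteness of $E$, there are finitely many $E$-orbits of $R$-visible pairs for each $R$.

\begin{lem}\label{lem:axial}
For each $\theta$ there is $R$ with the following property. If $d(x,y)\geq R$, then there is an axial domain $V$ so that $d_V(x,y)\geq\theta$ and $(V,x)$ is $R$-visible.
\end{lem}

\begin{proof}
We first ignore visibility. Let the \emph{level} of a domain be the largest size of a chain with that domain at the top, and let $\nu$ be the level of $T$. Choose $\theta\leq C_0<C_1<\dots<C_\nu$, each large in terms of the previous one. If $d(x,y)$ is large, then some $d_U(x,y)$ is at least $C_\nu$ by (H1). So we can choose $V$ of least level $l$ with $d_V(x,y)\geq C_l$. Then $d_W(x,y)<C_{l-1}$ for all $W\propnest V$.

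Consider a hierarchy path from $x*_Vx$ to $y*_Vx$. Its projection to each domain other than $V$ has diameter bounded in terms of $C_{l-1}$. By (H1), its projection to $\HH(V)$ is a parametrized quasi-geodesic with constants depending only on $C_{l-1}$. Hence $(V,w)$ is $R_0$-visible for every $w$ on the path, where $R_0$ depends only on $C_{l-1}$. If $C_l$ is large, we find points $w_1,w_2,w_3$ in order on the path, with far apart projections to $\HH(V)$, so that the pairs $(V,w_i)$ lie in one orbit. Thus $w_1=gw_2$ and $w_3=hw_2$ with $g,h\in\stab(V)$, and $V$ is axial by (G2).

To obtain visibility, choose $\theta'\geq\theta_0$ so that $d_V(x,x')\geq\theta'$ implies $d_V(x,y)\geq\theta$ whenever $x'$ is on a hierarchy path from $x$ to $y$. Apply the above, with $\theta'$, to $x$ and a point $x'$ at a suitable fixed distance along this path.
\end{proof}

The \emph{column} of a domain $V$ is $\Col(V)=\{1*_Vy:y\in E\}$.

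\begin{lem}\label{lem:Lambda}
Let $V\neq T$ be axial. There is a finitely generated $\Lambda_V<\stab(V)$ that contains a loxodromic on $\HH(V)$ and has $\Col(V)$ in a finite neighborhood. Any such group is at finite Hausdorff distance from $\{\lambda*y:\lambda\in\Lambda_V,\ y\in E\}$ and has no Morse element.
\end{lem}

\begin{proof}
Let $a\in\stab(V)$ be loxodromic. For a fixed large $n$, the points $1*y$ and $a^n*y$ are at bounded distance and have $d_V\geq\theta_0$. So the pairs $(V,1*y)$ are all $R$-visible for one $R$, and $\Col(V)$ meets finitely many $\stab(V)$-orbits. It therefore lies in a finite neighborhood of $\stab(V)$. As $\Col(V)$ is coarsely connected, we can let $\Lambda_V$ be generated by $a$ and all elements of $\stab(V)$ up to a sufficiently large length.

Since $\lambda*y=\lambda(1*\lambda^{-1}y)$, the set in the statement is $\Lambda_V\Col(V)$. This is at finite Hausdorff distance from $\Lambda_V$. Let $F=\{\lambda*1:\lambda\in\Lambda_V\}$. The maps $(f,e)\mapsto f*e$ and $w\mapsto(w*1,1*w)$ are coarsely Lipschitz coarse inverses between $F\times\Col(V)$ and $\Lambda_V\Col(V)$, for the metrics induced from $E$. Both factors are coarsely connected. The first is unbounded because it contains the points $a^n*1$, and the second is unbounded by (H5). Hence $\Lambda_V$, with its own word metric, is quasi-isometric to a product of two unbounded connected graphs. Now apply (G3).
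\end{proof}

The sets $g\Col(V)$ and $\Col(gV)$ are at finite Hausdorff distance. We can therefore choose the groups so that $\Lambda_{gV}$ is conjugate to $\Lambda_V$. The \emph{rows} of $V$ are the sets $\{\lambda*y:\lambda\in\Lambda_V\}$ for $y\in E$.

Let $d'$ be a left-invariant pseudometric on $E$, so that $d'\lesssim d$. Call $V$ \emph{$d'$-small} if $\Col(V)$ has finite $d'$-diameter. This property is $E$-invariant.

\begin{lem}\label{lem:small}
For all $R$ and $C$ there is $B$ with the following property. Suppose $V$ is $d'$-small, $(V,x)$ is $R$-visible, and $d_W(x,y)\leq C$ for all $W$ not orthogonal to $V$. Then $d'(x,y)\leq B$.
\end{lem}

\begin{proof}
There are finitely many orbits of $R$-visible pairs, so we may fix $(V,x)$. If $W\perp V$, then $y$ and $1*y$ have close projections to $\HH(W)$. For all other $W$, both projections are within a bounded distance of $\tau_W(1)$. So $y\approx1*y$ by (H1), and $1*y\in\Col(V)$.
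\end{proof}

\subsection{Centralizers}
The next lemma, combined with (P), produces commuting elements. It is related to the flat torus theorem for HHGs of Azuelos and Hagen \cite{AH}.

\begin{lem}\label{lem:displacement}
Let $a,s\in\stab(V)$, with $a$ loxodromic on $\HH(V)$.
\begin{enumerate}
\item If $s$ fixes the attracting point of $a$, then $s$ moves the points $a^n*1$, for $n\geq0$, a bounded distance.
\item If $\Lambda<\stab(V)$ and $s$ fixes both endpoints of $\lambda a\lambda^{-1}$ for every $\lambda\in\Lambda$, then $s$ moves the points $\lambda*1$, for $\lambda\in\Lambda$, a bounded distance.
\end{enumerate}
\end{lem}

\begin{proof}
The points $\tau_V(a^n)$ form a quasi-geodesic, and any $\rho^W_V$ is near only a bounded stretch of it. Applying (H2) on each side of this stretch gives $D$ so that $d_W(a^m,a^n)\leq D$ for all $W\propnest V$ and all $m,n$.

Let $w$ be $a^n$ in the first case and $\lambda$ in the second. We have $s(w*1)=sw*s$, so by (H1) it suffices to bound $d_W(w,sw)$ for $W\nest V$. In the first case, $s$ moves the points of a quasi-geodesic ray toward its fixed point a bounded distance. In the second, it moves the points of a uniform quasi-geodesic between two of its fixed points a distance bounded in terms of its translation length. In both cases $d_V(wa^j,swa^j)$ is uniformly bounded for $j\geq0$.

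For $W\propnest V$, choose $j$ so large that $\rho^W_V$ is far from $\tau_V(wa^j)$. Then $d_W(wa^j,swa^j)$ is bounded by (H2), and $d_W(w,sw)$ exceeds it by at most $2D$ and a uniform constant.
\end{proof}

We also need a splitting theorem of a kind familiar from CAT(0) geometry.

\begin{prop}\label{prop:splitting}
Let $J<E$ be finitely generated, and put $C=C_E(J)$ and $N=N_E(J)$. Then $C$ is finitely generated and $C\cdot C_N(C)$ has finite index in $N$.
\end{prop}

\begin{proof}
Let $I$ be the injective space from (H8), and let $\Delta(I)$ be the set of functions $f\colon I\to\mathbb R$ with $f(p)+f(p')\geq d(p,p')$. Lang constructs an isometry-equivariant map $\Delta(I)\to I$ that is 1-Lipschitz for the supremum distance \cite[Propositions 3.1 and 3.7]{Lan}.

Let $\Sigma$ be a finite symmetric generating set of $J$ whose elements move some point of $I$ by at most $R$. For $x\in I$, define
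\[f_x(p)=\sup_{w\in J}\bigl(d(wx,p)-R|w|_\Sigma\bigr).\]
This is finite by the choice of $R$, and $f_x\in\Delta(I)$ because $f_x\geq d(x,\cdot)$. The map $x\mapsto f_x$ is 1-Lipschitz and $C$-equivariant, and each $s\in\Sigma$ moves $f_x$ by at most $R$. Composing with Lang's map gives a 1-Lipschitz $C$-equivariant map $\Phi_\Sigma\colon I\to I$ whose image is moved at most $R$ by $\Sigma$. This image is connected, and $C$ acts on it coboundedly by (P). So $C$ has a finite generating set $\Sigma_C$.

Fix $o\in I$ and let $n\in N$. The set $n\Sigma n^{-1}$ also generates $J$, and the same $R$ works for it. The point $y=\Phi_{n\Sigma n^{-1}}(o)$ is moved at most $R$ by $n\Sigma n^{-1}$, and at most $d(o,to)$ by each $t\in\Sigma_C$. Choose $g\in E$ with $go\approx y$. Then $\Sigma$ moves $n^{-1}g$ a bounded distance, and $\Sigma_C$ moves $g$ a bounded distance. By (P), there is a finite set $F$, independent of $n$, with $n^{-1}g\in CF$ and $g\in C_E(C)F$.

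Thus $N$ is covered by finitely many double cosets $C_E(C)uC$, and we may take $u\in N$. Since $C$ is normal in $N$, the intersection of such a double coset with $N$ is $C_N(C)Cu$.
\end{proof}

\section{Geometric finiteness of $G$}\label{sec:wgf}

From now on, $E=E_G$ is an HHG and $X$ is the graph in (H6).

\subsection{$G$ is weakly geometrically finite}

\begin{lem}\label{lem:criterion}
Let $d'$ be a left-invariant pseudometric on $E$. If every axial $V\neq T$ is $d'$-small, then $d'\lesssim d_X$.
\end{lem}

\begin{proof}
We must bound $d'(x,y)$ when $x=u*_Uw$ and $y=u'*_Uw$ with $U\neq T$. If no unbounded domain is nested in $U$, then $x\approx y$ by (H1). Otherwise, (H5) provides points $x'=u*_Uw'$ arbitrarily far from $x$. Lemma \ref{lem:axial} gives an axial $V$ with $d_V(x,x')$ large and $(V,x)$ $R$-visible, for a uniform $R$. As $x$ and $x'$ have close projections to all domains not orthogonal to $U$, we have $V\perp U$. The points $x$ and $y$ have close projections outside the domains nested in $U$, and those domains are orthogonal to $V$. Lemma \ref{lem:small} now applies.
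\end{proof}

\begin{cor}\label{cor:reducible}
The orbit map $X\to\C(S^z)$ is coarsely Lipschitz. For each axial $V\neq T$, the group $q(\stab(V))$ preserves a multicurve on $S$.
\end{cor}

\begin{proof}
The group $\Lambda_V$ has no Morse element, so by (G3) it contains no pseudo-Anosov element of $\mcg(S;z)$. By (M1) it has bounded orbits in $\C(S^z)$, so $\Col(V)$ has bounded image there. Lemma \ref{lem:criterion} gives the first statement.

The infinite group $\stab(V)$ preserves $\rho^V_T$, so it has bounded orbits in $X$, and hence in $\C(S^z)$. By (M1) it preserves a multicurve on $S^z$. Forgetting $z$ gives the required multicurve on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $V_1,\dots,V_k$ represent the orbits of axial domains other than $T$. By Corollary \ref{cor:reducible}, a finite index subgroup of $q(\stab(V_i))$ fixes a curve $c_i$. We check the three items of Definition \ref{defn:wgf}.

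Centralizers in $E$ are finitely generated by Proposition \ref{prop:splitting}. Hence so is every $G_c$.

An infinite reducible subgroup of $G$ has a finite index subgroup in $q(C_E(\gamma))$, for some $\gamma\in K$ representing a curve. By (H7), a finite index subgroup of $C_E(\gamma)$ fixes some $V\in\Lox(\gamma)$, and $V$ is axial. If $V=T$, then $C_E(\gamma)$ is virtually cyclic by acylindricity and has finite image in $G$, a contradiction. So $V$ is a translate of some $V_i$, which proves the second item.

Each $q(\Lambda_{V_i})$ is bounded in $\widehat G$. By Lemma \ref{lem:criterion}, $q$ induces a coarsely Lipschitz map $X/K\to\widehat G$. Since $K$ acts acylindrically on $X$, composing with the map of Theorem \ref{thm:lipschitz} gives a coarsely Lipschitz map
\begin{equation}\label{eq:retraction}
r\colon\C(S)\to\widehat G.
\end{equation}
It is $G$-equivariant because $y\Min(\gamma)=\Min(y\gamma y^{-1})$ for all $y\in E$. So for a fixed curve $c$,
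\[d_{\widehat G}(g,h)\lesssim d_{\widehat G}(r(gc),r(hc))\lesssim d_{\C(S)}(gc,hc).\]
The reverse inequality holds because each $G_{c_i}$ has bounded orbits in $\C(S)$.
\end{proof}

\subsection{Parabolic geometric finiteness}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose $G$ is PGF. An infinite order element is either conjugate into a peripheral subgroup or loxodromic on the coned-off graph. In the first case it has a power that is a multitwist, and in the second it is pseudo-Anosov.

Conversely, suppose $G$ has no partial pseudo-Anosov. Let $G_0$ be the kernel of the action of $G$ on $H_1(S;\Z/3)$. By (M2), each $G_0\cap G_c$ is an abelian group of multitwists. If $t\in G_0$ is a multitwist and $c$ is in its support, then the centralizer of $t$ in $G_0$ fixes $c$, and so equals $G_0\cap G_c$. Call these centralizers \emph{cusp groups}.

A cusp group $A$ is the centralizer in $G_0$ of each of its non-trivial elements, so distinct cusp groups intersect trivially. If $\sigma_A$ is the union of the supports of the elements of $A$, then $A=G_0\cap G_c$ for each curve $c$ of the multicurve $\sigma_A$. This has two consequences. First, $N_G(A)$ is the stabilizer of $\sigma_A$ and contains $A$ with finite index. Second, if $A'\neq A$ is another cusp group, then every curve of $\sigma_A$ crosses $\sigma_{A'}$, since otherwise $A'$ would fix that curve.

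If $G_{c_i}$ is infinite, then $G_0\cap G_{c_i}$ lies in a unique cusp group, which $G_{c_i}$ must normalize. Choose pairwise non-conjugate cusp groups $A_1,\dots,A_m$ so that each infinite $G_{c_i}$ is conjugate into some $H_j=N_G(A_j)$. Let $G'$ be the Cayley graph of $G$ with the $H_j$ coned off. The identity $\widehat G\to G'$ and the orbit map $G'\to\C(S)$ are coarsely Lipschitz. As above, \eqref{eq:retraction} shows that $G'\to\C(S)$ is a quasi-isometric embedding. In particular, $G'$ is hyperbolic.

By \cite[Proposition 4.28]{DGO}, relative hyperbolicity now follows from this statement: for all $j$ and $n$, only finitely many $h\in H_j$ are joined to $1$ by a path of length at most $n$ in $G'$ that uses no cone edge of the coset $H_j$ itself. Let $c$ be a curve of $\sigma_{A_j}$. Any other coned-off coset $gH_l$ has $gA_lg^{-1}\neq A_j$. So $g\sigma_{A_l}$ crosses $c$, and it has bounded intersection with all the markings in $gH_l$. Each edge of the path therefore changes the projection to the annulus about $c$ by a bounded amount. This bounds the twisting of $h$ about every curve of $\sigma_{A_j}$. As $A_j$ has finite index in $H_j$, there are finitely many such $h$.
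\end{proof}

\section{Undistortion of $G$}\label{sec:undistorted}

In this section we also assume that $G$ does not contain $\Z\times F_2$. After passing to a finite index subgroup, $G$ is pure, and hence so is $E$. By (M2), virtually solvable subgroups of $G$ are abelian, and the centralizer of each non-trivial element is abelian. It follows that non-abelian subgroups have trivial centralizer. It also follows that maximal abelian subgroups are self-normalizing, and distinct ones intersect trivially.

\subsection{Stabilizers of subsurfaces}

\begin{lem}\label{lem:stabilizers}\
\begin{enumerate}
\item Let $Y$ be a connected non-annular subsurface with $G_Y$ non-abelian. Then $G_Y\to\mcg(Y)$ is injective or has finite image.
\item If $c$ is in the support of a multitwist in $G$, then $G_c$ is abelian.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:splitting} to $J=K_Y$. It shows that the kernel $q(C)$ and a subgroup commuting with it generate a finite index subgroup of $G_Y$. If both were non-trivial, then $G_Y$ would be virtually abelian, hence abelian. This proves the first item.

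For the second, let $t$ be the multitwist and let $\gamma\in K$ generate the stabilizer of a lift $\tilde c\subseteq\widetilde S$ of $c$. Cut $\widetilde S$ along the lifts of the support of $t$, and let $K_1,K_2$ be the stabilizers of the two pieces adjacent to $\tilde c$. These are finitely generated, non-abelian, and contain $\gamma$. The multitwist has lifts $t_1,t_2\in E$ so that $t_i$ centralizes $K_i$ and $t_1t_2^{-1}=\gamma^m$ with $m\neq0$. In particular, $\langle t_1,t_2,\gamma\rangle$ is abelian.

Choose $V\in\Lox(\gamma)$ and a power $a$ of $\gamma$ that is loxodromic on $\HH(V)$. A finite index subgroup of $\langle t_1,t_2,\gamma\rangle$ fixes $V$ and both endpoints of $a$. Signed translation length along the axis is a homomorphism on this abelian group. So a power of one of the $t_i$, say $t_1$, is loxodromic on $\HH(V)$ with the same endpoints as $a$.

By (H7), each of the finitely generated groups $C_E(\gamma)$ and $K_1$ now has a finite index subgroup fixing $V$ and both endpoints of $a$. Let $\Sigma$ be the union of finite generating sets for these two subgroups. By Lemma \ref{lem:displacement} and (P), some $u\neq1$ centralizes $\Sigma$. Since $u$ centralizes a non-abelian subgroup of $K$, it is not in $K$. Thus $q(u)\neq1$ centralizes a finite index subgroup of $G_c$, and $G_c$ is abelian.
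\end{proof}

\subsection{The image of a product region}

\begin{prop}\label{prop:trichotomy}
For each axial $V\neq T$, one of the following holds.
\begin{enumerate}
\item[(a)] $q(\Lambda_V)$ is abelian.
\item[(b)] $q(\Col(V))$ is bounded in $G$.
\item[(c)] The images in $G$ of the rows of $V$ have uniformly bounded diameter.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda=\Lambda_V$, $H=q(\Lambda)$, and $L=\Lambda\cap K$. Assume $H$ is non-abelian. We begin with a criterion for (c).

\begin{itemize}
\item[$(\star)$] Suppose $b\in\Lambda$ is loxodromic on $\HH(V)$ and $\Sigma\subseteq\stab(V)$ is a finite set fixing the endpoints of every $\Lambda$-conjugate of $b$. If $\langle q(\Sigma)\rangle$ is non-abelian, then (c) holds.
\end{itemize}
Indeed, the row $\{\lambda*1\}$ lies in finitely many cosets of $C_E(\Sigma)$ by Lemma \ref{lem:displacement} and (P). Since $C_E(\Sigma)<K$, this row has bounded image. Given $y$, choose $\lambda_0\in\Lambda$ with $\lambda_0\approx1*y$. Then $\lambda*y\approx\lambda*\lambda_0=\lambda_0(\lambda_0^{-1}\lambda*1)$. So every row is uniformly close to a translate of the first one, which proves $(\star)$.

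\textbf{Case 1: $\Lambda$ has a finite orbit in $\partial\HH(V)$.} A finite index subgroup $\Lambda'$ then fixes the attracting point of some loxodromic $a\in\Lambda'$. Let $\Sigma$ be a finite generating set of $\Lambda'$, and put $w_n=a^n*1$. For $n\geq0$, the tuples $(w_n^{-1}sw_n)_{s\in\Sigma}$ take finitely many values by Lemma \ref{lem:displacement}. So do the domains $w_n^{-1}V$, since the pairs $(V,w_n)$ are uniformly visible.

Hence there are $m,n$ with $n-m$ arbitrarily large so that $u=w_nw_m^{-1}$ fixes $V$ and centralizes $\Lambda'$. As $u$ commutes with $a$ and moves a point far along its axis, $u$ is loxodromic with the same endpoints as $a$. Thus $\Lambda'$ fixes both endpoints, and they form the limit set of $\Lambda$. Since $q(\Lambda')$ is non-abelian, $(\star)$ applies.

\textbf{Case 2: $\Lambda$ has general type and $L$ has unbounded orbits in $\HH(V)$.} Then $L$ has general type. So it is non-abelian and contains a loxodromic $b$. The group $\Lambda$ is reducible on $S^z$. Let $Y^z$ be the component containing $z$ of the complement of its canonical reduction multicurve, and let $K_Y=\pi_1(Y,z)$. Then $\Lambda$ normalizes $K_Y$, so $L<N_K(K_Y)=K_Y$. In particular $K_Y$ is non-abelian, and $\Lambda$ acts non-trivially on $Y^z$.

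By (M2), $\Lambda$ contains an element that is pseudo-Anosov on $Y^z$. Since $\Lambda$ has no Morse element, (G3) shows that it does not act faithfully on $Y^z$. So $C=C_E(K_Y)$ is non-trivial, and it meets $K$ trivially. As $H<G_Y$, Lemma \ref{lem:stabilizers} shows that $q(C)$ has finite index in $G_Y$.

The group $C$ commutes with every $\Lambda$-conjugate of $b$, because these lie in $L$. By (H7), a finite index subgroup of $C$ fixes $V$. It then fixes the endpoints of all these conjugates, and it has non-abelian image in $G$. Again $(\star)$ applies.

\textbf{Case 3: $\Lambda$ has general type and $L$ has bounded orbits in $\HH(V)$.} We prove (b). By (M2), the non-solvable group $H$ has non-abelian image in $\mcg(Y)$ for some component $Y$ of the complement of its canonical reduction multicurve. Possibly $Y=S$. By Lemma \ref{lem:stabilizers}, $G_Y$ embeds in $\mcg(Y)$. So $H$ acts on $\C(Y)$ acylindrically and with general type.

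The space $\HH(V)$ is equivariantly quasi-isometric to a countable graph. So by (G4), some $b\in\Lambda$ is loxodromic on both $\HH(V)$ and $\C(Y)$. Then $\beta=q(b)$ is a Morse element of $H$ by (G3). Its centralizer in $G$ preserves $Y$, and so contains $\langle\beta\rangle$ with finite index.

Since $L$ has bounded orbits, $\psi(q(\lambda))=\tau_V(\lambda)$ defines a coarsely Lipschitz map $\psi\colon H\to\HH(V)$. For $y\in E$ and $n\in\Z$, choose an element of $\Lambda$ uniformly close to $b^n*y$ and let $h_n^y\in H$ be its image. Consecutive points $h_n^y,h^y_{n+1}$ are uniformly close in $H$, and $\psi(h_n^y)\approx\tau_V(b^n)$. Thus $n\mapsto h_n^y$ is a quasi-geodesic in $H$ with constants independent of $y$.

By Lemma \ref{lem:displacement}, applied to $b$ and $b^{-1}$, and by (P), the points $b^n*1$ lie in finitely many cosets of $C_E(b)$. So $(h_n^1)$ lies in a finite neighborhood of $\langle\beta\rangle$. Each $(h_n^y)$ is at finite distance from $(h_n^1)$, so it also lies in a finite neighborhood of $\langle\beta\rangle$. Because $\beta$ is Morse, the size of this neighborhood can be taken independent of $y$. In particular, $h_0^y\approx\beta^j$ for some $j$. Applying $\psi$ gives $\tau_V(1)\approx\tau_V(b^j)$, which bounds $j$. Hence $q(1*y)\approx h_0^y$ stays bounded.
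\end{proof}

Choose pairwise non-conjugate maximal abelian subgroups $A_1,\dots,A_m$ of $G$ so that each abelian $q(\Lambda_V)$ is conjugate into one of them. Let $G^\circ$ be the Cayley graph of $G$ with the $A_j$ coned off. We write $d^\circ$ for its metric and for the pullback of this metric to $E$.

\begin{cor}\label{cor:one_small}
If $V$ and $V'$ are orthogonal axial domains, then one of them is $d^\circ$-small.
\end{cor}

\begin{proof}
Each of (a) and (b) implies smallness, so suppose both domains satisfy (c). Take loxodromics $a\in\Lambda_V$ and $a'\in\Lambda_{V'}$ and put
\[x_{m,n}=a^m*_V(a'^n*_{V'}1)\approx a'^n*_{V'}(a^m*_V1).\]
The two expressions are close by (H1). Both project near $a^m$ in the domains nested in $V$, near $a'^n$ in those nested in $V'$, and near $1$ in all others.

For fixed $n$, the points $x_{m,n}$ lie in a row of $V$. For fixed $m$, they lie near a row of $V'$. So the whole family has bounded image in $G$, and there are $k_{m,n}\in K$ with $k_{m,n}\approx x_{m,n}$. The map $\Z^2\to K$ so defined is Lipschitz. Projecting to $\HH(V)$ and $\HH(V')$ shows that it is a quasi-isometric embedding. This contradicts the hyperbolicity of $K$.
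\end{proof}

\subsection{Undistortion modulo abelian subgroups}
For $x,y\in E$, define the interval $I(x,y)=\{\mu(x,y,w):w\in E\}$. Intervals form thin triangles in $G^\circ$.

\begin{lem}\label{lem:thin}
For all $a,b,c\in E$, each point of $I(a,c)$ is at bounded $d^\circ$-distance from $I(a,b)\cup I(b,c)$.
\end{lem}

\begin{proof}
Let $w\in I(a,c)$, and put $w_1=\mu(a,b,w)$, $w_2=\mu(b,c,w)$, and $m=\mu(a,b,c)$. In each $\HH(U)$, the point $w$ projects near one of the two legs joining the center of $a,b,c$ to $c$ or to $a$. On the first leg, the projections satisfy $w\approx w_2$ and $w_1\approx m$. On the second, they satisfy $w\approx w_1$ and $w_2\approx m$.

Fix a large $\theta$, and suppose $d_{U_1}(w,w_1)\geq\theta$ and $d_{U_2}(w,w_2)\geq\theta$. Then $\{w,w_2\}$ and $\{w_1,m\}$ project to two far apart clusters in $\HH(U_1)$, while $\{w,w_1\}$ and $\{w_2,m\}$ project to two far apart clusters in $\HH(U_2)$. In particular $U_1\neq U_2$. If $U_2\propnest U_1$ or $U_2\trans U_1$, then $\rho^{U_2}_{U_1}$ is far from one of the clusters in $\HH(U_1)$. By (H2), the two points of that cluster are close in $\HH(U_2)$, which is false. The case $U_1\propnest U_2$ is symmetric. Hence $U_1\perp U_2$.

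Let $R$ be given by Lemma \ref{lem:axial} for $\theta$. We are done if some $d(w,w_i)$ is less than $R$. Otherwise there are axial domains $V_1,V_2$ with $d_{V_i}(w,w_i)\geq\theta$ and $(V_i,w)$ $R$-visible. They are orthogonal, so by Corollary \ref{cor:one_small} one of them, say $V_1$, is $d^\circ$-small. Every domain $W$ with $d_W(w,w_2)\geq\theta$ is orthogonal to $V_1$. Lemma \ref{lem:small} therefore bounds $d^\circ(w,w_2)$.
\end{proof}

Let $\|g\|$ denote word length in $\mcg(S)$.

\begin{prop}\label{prop:relative}
For all $g\in G$, we have $d^\circ(1,g)\lesssim\|g\|$.
\end{prop}

\begin{proof}
If $k,k'\in K$ are adjacent in $K$, then $I(k,k')$ is at bounded distance from $K$. Repeatedly bisecting a geodesic in $K$ and applying Lemma \ref{lem:thin} gives
\begin{equation}\label{eq:log}
d^\circ(1,w)\lesssim\log|k|_K\quad\text{for all }k\in K-\{1\}\text{ and }w\in I(1,k).
\end{equation}

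By Corollary \ref{cor:reducible}, there are $k_1,k_2\in K$ that are independent loxodromics on $\HH(T)$. The pairwise Gromov products of the projections of the four elements $k_i^{\pm M}$, based at $\tau_T(1)$, are bounded independently of $M$. So for each $x\in E$, there is $k\in\{k_1^M,k_2^M\}$ for which $(x|k)_1$ and $(x|k^{-1})_1$ are bounded independently of $x$ and $M$.

Fix $M$ large. Then the projections of $x,1,k,kx$ to $\HH(T)$ lie in order near a geodesic, and the segments $[x,1]$ and $[k,kx]$ are far apart. For $U\neq T$, the set $\rho^U_T$ is far from one of these segments. So $d_U(x,1)$ or $d_U(k,kx)$ is bounded by (H2), and $d_U(1,k)$ is bounded because $M$ is fixed. Thus $1$ projects near a geodesic from $x$ to $kx$ in every domain. That is, $\mu(x,kx,1)\approx1$.

Given $g$, lift a shortest word for it to obtain $y\in q^{-1}(g)$ of length $\lesssim\|g\|$ in $\mcg(S;z)$. Apply the above to $x=y^{-1}$ and translate by $y$. We find that $y$ is close to $I(1,yky^{-1})$. Each generator of $\mcg(S;z)$ multiplies lengths in $K$ by a bounded factor, so $\log|yky^{-1}|_K\lesssim\|g\|$. Now use \eqref{eq:log}.
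\end{proof}

\subsection{$G$ is undistorted}
It remains to remove the cones. Call a coset $P=gA_j$ a \emph{flat}, and put $A_P=gA_jg^{-1}$. Distinct flats have distinct groups $A_P$.

A \emph{coordinate} of $P$ is a subsurface $Y$ that is a pseudo-Anosov component of an element of $A_P$, or the annulus about a curve in the support of a multitwist in $A_P$. The coordinates of $P$ are finite in number and pairwise disjoint. For each of them, $\pi_Y(P)$ is a uniform quasi-line in $\C(Y)$. Let $d_{P,Y}(x,y)$ be the distance between the closest point projections of $\pi_Y(x)$ and $\pi_Y(y)$ to this quasi-line.

\begin{lem}\label{lem:flats}
Let $P$ be a flat.
\begin{enumerate}
\item If $x,y\in P$, then $d_G(x,y)\lesssim\sum_Yd_{P,Y}(x,y)$, where $Y$ ranges over the coordinates of $P$.
\item If $Y$ is a coordinate of $P$ and $P'\neq P$ is a flat, then $P'$ has bounded $d_{P,Y}$-diameter.
\end{enumerate}
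\end{lem}

\begin{proof}
Signed translation length along $\pi_Y(P)$ is a homomorphism $\phi_Y\colon A_P\to\mathbb R$. For the non-annular coordinates these have cyclic image, and their common kernel is the group of multitwists in $A_P$. On that kernel, the annular $\phi_Y$ have discrete image and no common kernel. So $(\phi_Y)_Y$ embeds $A_P$ as a discrete subgroup of a Euclidean space. This proves the first item, as there are finitely many orbits of flats.

For the second item, first suppose $Y$ is not active for any element of $A_{P'}$. The same then holds for each $A_{P'}$-translate of $Y$. Applying (M4) to one generator of $A_{P'}$ at a time shows that $\pi_Y(P')$ is uniformly bounded.

If $Y$ is active for an element of $A_{P'}$, then $A_{P'}$ preserves $Y$. So $G_Y$ contains two maximal abelian subgroups and is non-abelian. By Lemma \ref{lem:stabilizers}, $Y$ is not an annulus and $G_Y$ embeds in $\mcg(Y)$. Thus $A_P$ and $A_{P'}$ are generated by pseudo-Anosovs on $Y$. These have bounded translation lengths and uniform quasi-axes $\pi_Y(P)$ and $\pi_Y(P')$. If the axes had a long overlap, acylindricity would give commuting non-trivial powers of the generators. That would force $A_P=A_{P'}$.
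\end{proof}

The final step is an analogue, for subsurface projections, of Osin's estimate for isolated components of polygons \cite{Osi}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $1=p_0,\dots,p_n=g$ be a geodesic in $G^\circ$. By Proposition \ref{prop:relative}, it suffices to prove $d_G(1,g)\lesssim\|g\|+n$. Each step from $p_{i-1}$ to $p_i$ is a generator or lies in a flat $P_i$, and no flat is used twice.

Fix one of the colors in (M3). Each $P_i$ has at most one coordinate $Y_i$ of this color. For the indices $i$ where it has one, write $d_i=d_{P_i,Y_i}$. By Lemma \ref{lem:flats}(1), it is enough to prove
\begin{equation}\label{eq:goal}
\sum_id_i(p_{i-1},p_i)\lesssim\|g\|+n.
\end{equation}

Consider the finite family made up of the quasi-lines $\pi_{Y_i}(P_i)$ and the points $p_0,\dots,p_n$, each point being viewed as a one-point space. Project the $j$-th line to the $i$-th by projecting the flat $P_j$. These projections are bounded by Lemma \ref{lem:flats}(2). Moreover, for $x\in G$ and $i\neq j$, one of $d_i(x,P_j)$ and $d_j(x,P_i)$ is bounded. When $Y_i\neq Y_j$, this is the Behrstock inequality, because $\pi_{Y_i}(P_j)$ is close to $\pi_{Y_i}(\partial Y_j)$. When $Y_i=Y_j$, it holds because the two quasi-lines have bounded projection to each other in the hyperbolic space $\C(Y_i)$.

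The family thus satisfies the projection axioms of Bestvina, Bromberg, and Fujiwara with uniform constants. By \cite[Theorems A and B]{BBF}, it embeds in a uniform quasi-tree whose closest point projections coarsely agree with the given ones. Passing to a simplicial tree, we obtain vertices $v_0,\dots,v_n$ and lines $L_i$. The length of $[v_j,v_k]\cap L_i$ is comparable to $d_i(p_j,p_k)$, up to uniform additive and multiplicative constants. In particular, $[v_{k-1},v_k]\cap L_i$ has bounded length when $k\neq i$.

The closed path with sides $[v_0,v_1],\dots,[v_{n-1},v_n],[v_n,v_0]$ reduces to a point by cancelling edges. This gives a non-crossing pairing of its edges in which paired edges have the same image in the tree and lie on different sides. Form a graph on the $n+1$ sides by joining two sides when they contain paired edges. This graph is outerplanar, so it has at most $2n$ edges. Each edge of $[v_{i-1},v_i]\cap L_i$ is paired with an edge of $[v_n,v_0]\cap L_i$, or with an edge of $[v_{k-1},v_k]\cap L_i$ for a side adjacent to $[v_{i-1},v_i]$ in this graph. Summing over $i$ gives
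\[\sum_id_i(p_{i-1},p_i)\lesssim\sum_id_i(1,g)+n.\]

Finally, fix a subsurface $Y$. For each $i$ with $Y_i=Y$ and $d_i(1,g)$ large, a geodesic from $\pi_Y(1)$ to $\pi_Y(g)$ runs along $\pi_Y(P_i)$ for length $d_i(1,g)$, up to a bounded error. These stretches have bounded pairwise overlaps, so they become disjoint once a bounded amount is trimmed from each. Therefore
\[\sum_id_i(1,g)\lesssim\sum_{Y\in\{Y_i\}}d_Y(1,g)+n\lesssim\|g\|+n,\]
where the last step is the distance formula in $\mcg(S)$. This proves \eqref{eq:goal}.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
In the first item, one implication is Theorem \ref{thm:B}. For the other, the peripheral subgroups of a torsion free PGF group with no $\Z^2$ are cyclic. Such groups have hierarchically hyperbolic extensions by \cite[Theorem 1.2]{DDLRS}.

In the second item, suppose $E_G$ is an HHG. Each $G_c$ is a torsion subgroup of a virtually torsion free group, so it is finite. By Theorem \ref{thm:A}, $G$ is convex cocompact, and so $E_G$ is hyperbolic \cite{Ham}. Conversely, hyperbolic groups are HHGs.
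\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundles}]
If the monodromy is injective, apply Theorem \ref{thm:C}. Otherwise, let $C$ be the centralizer of $K$ in $\pi_1(M)$. Its image in $Q$ is the kernel of the monodromy. By Proposition \ref{prop:splitting} with $J=K$, this kernel and its centralizer generate a finite index subgroup of $Q$. If $Q$ is cyclic, the kernel has finite index. If $Q$ is not cyclic, a non-trivial normal subgroup of $Q$ has trivial centralizer, and again the kernel has finite index.

An Atiyah--Kodaira manifold \cite{Ati,Kod} is built from a free double cover $\Sigma\to\Sigma_0$ of closed hyperbolic surfaces. Its base is a finite cover of $\Sigma_0$, and its fiber is a cover of $\Sigma$ branched over the two preimages of a point $z_0$ moving in $\Sigma_0$. The monodromy along a loop $\gamma$ is a lift of the push of $z_0$ along the image of $\gamma$.

The mapping classes of $(\Sigma_0,z_0)$ that lift form a finite index subgroup, and each has boundedly many lifts. So the length of the monodromy of $\gamma$ is at most linear in the length of the point push in $\mcg(\Sigma_0;z_0)$. The point pushing subgroup is exponentially distorted \cite{BFP}, so the monodromy is not a quasi-isometric embedding. It has infinite image because the signature is non-zero.
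\end{proof}

We end by showing that the converse of Theorem \ref{thm:A} fails.

\begin{example}\label{ex:not_sufficient}
Let $c$ separate $S$ into $Y_1$ and $Y_2$. Let $f_1,f_2$ be supported on $Y_1$ and freely generate a subgroup of $\mcg(Y_1)$. Let $h$ be supported and pseudo-Anosov on $Y_2$. The free group $G=\langle f_1h,f_2\rangle$ equals $G_c$, so it is weakly geometrically finite. However, on every finite index subgroup of $G$, restriction to $Y_2$ has non-trivial kernel and infinite image. By Lemma \ref{lem:stabilizers}, $E_G$ is not an HHG.
\end{example}

\end{document}
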